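\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\ft}{\widehat}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[The Critical Dimension for Box Minorants]{The Critical Dimension in the Beurling-Selberg Box Minorant Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

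\begin{abstract}
We prove that the indicator function of $Q_N=[-1,1]^N$ has a minorant of positive mass with Fourier transform supported in $Q_N$ if and only if $N\leq 14$. The critical dimension was previously known to lie between $5$ and $717$. More generally, a minorant of positive mass with spectrum in $\prod_n[-\delta_n,\delta_n]$ exists if and only if $\sum_n\rho(\delta_n)<1$, where $\rho$ is the value of an extremal problem in one variable. We solve that problem for $\delta\leq1$ and find its asymptotics as $\delta\to\infty$. It follows that the critical dimension for the spectrum $[-\delta,\delta]^N$ is asymptotic to $e^{2\pi\delta}/(8\pi\sqrt\delta)$.
\end{abstract}

\maketitle

\section{Introduction}
Write $Q_N=[-1,1]^N$ and fix $\delta>0$. By the spectrum of a function we mean the support of its Fourier transform. This paper is about the following question.

\begin{question}\label{mainQuestion}
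Is there an integrable function $F:\R^N\to\R$ with these three properties?
\begin{enumerate}[$(i)$]
\item $F\leq \mathbf 1_{Q_N}$ on $\R^N$;
\item the spectrum of $F$ lies in $[-\delta,\delta]^N$;
\item $\int_{\R^N}F(\bx)d\bx>0$.
\end{enumerate}
\end{question}

For $N=1$ the answer is positive exactly when $\delta>\frac12$, by the work of Selberg \cite{S,V}. In higher dimensions Selberg combined one dimensional majorants and minorants to get a positive answer for $\delta>N-\frac12$; see the Appendix of \cite{CEGK}. Kunis, M\"oller, Peter and von der Ohe \cite[Lemma 2.1 and its proof]{KMPO}, in their work on Ingham's inequality, constructed functions that give a positive answer whenever $\pi\delta>(\Gamma(p+\frac32)N)^{1/p}$ for some even $p$. The best choice of $p$ leads to the range $\delta>(\frac1\pi+o(1))\log N$.

Much less was known in the negative direction. It is pointed out in \cite{KMPO}, on the basis of a bound of Olevskii and Ulanovskii \cite{OU}, that constructions of this kind need $\delta\to\infty$ as $N\to\infty$. Carruth, Elkies, Gon\c calves and Kelly \cite{CEGK} studied the case $\delta=1$. They proved that the answer is positive for $N\leq5$ and, by a computer assisted linear programming bound, that it is negative for $N>717$. Their floating point computations suggested that $717$ could be lowered to $125$. We are not aware of any later improvement of these bounds.
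\smallskip

Our main theorem closes this gap.

\begin{theorem}\label{thm14}
For $\delta=1$, Question \ref{mainQuestion} has a positive answer if and only if $N\leq14$.
\end{theorem}

We also locate the critical value of $\delta$ in high dimensions, with an error that tends to zero.

\begin{theorem}\label{thmThreshold}
For each $N$ there is a number $\delta_c(N)$ such that Question \ref{mainQuestion} has a positive answer if and only if $\delta>\delta_c(N)$. As $N\to\infty$,
\[
\delta_c(N)=\frac{\log N}{2\pi}+\frac{\log\log N}{4\pi}+\frac{\log(32\pi)}{4\pi}+O\Big(\frac1{\sqrt{\log N}}\Big).
\]
\end{theorem}

The analogous question for Euclidean balls reduces to one variable by radial symmetry; it was studied by Holt and Vaaler \cite{HV} and settled by Gon\c calves \cite{G}. The box has no such symmetry. Nevertheless we show that Question \ref{mainQuestion} is also equivalent to a problem in one variable. If any minorant of positive mass exists, then Selberg's way of combining one dimensional functions produces one, provided those functions are chosen optimally. None of the proofs needs a computer.

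\section{Main Results}
Throughout, $I=[-1,1]$ and $E=\{x\in\R:|x|\geq1\}$. An integral with no domain or measure indicated is a Lebesgue integral over the whole space. Let $\B_\delta$ be the space of continuous, integrable, real valued functions on $\R$ with spectrum in $[-\delta,\delta]$. Define
\begin{equation}\label{rho}
\rho(\delta)=\inf\frac{\int u}{\int g},
\end{equation}
where the infimum runs over the pairs $g,u\in\B_\delta$ such that:
\begin{enumerate}[(I)]
\item $g\geq0$ and $u\geq0$ on $\R$, and $g\not\equiv0$;
\item $g\leq u$ on $E$.
\end{enumerate}
We call such a pair $(g,u)$ \emph{admissible}. The function $\rho$ is non-increasing, and the choice $u=g$ shows that $\rho\leq1$. We will see in Lemma \ref{upperLemma} that $\rho>0$.

\begin{theorem}\label{thmReduction}
Let $\delta_1,\dots,\delta_N>0$. There is an integrable $F\leq\mathbf 1_{Q_N}$ with positive integral and spectrum in $\prod_{n=1}^N[-\delta_n,\delta_n]$ if and only if
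\[
\rho(\delta_1)+\dots+\rho(\delta_N)<1.
\]
In particular, Question \ref{mainQuestion} has a positive answer if and only if $N<1/\rho(\delta)$.
\end{theorem}

Thus the largest dimension with a positive answer is $N_c(\delta)=\lceil1/\rho(\delta)\rceil-1$, and it remains to compute $\rho$. Put $c=\pi\delta$. For $\frac12<\delta<1$ let $\A_\delta=[0,\frac1{2\delta})$, and let $\A_1=(0,\frac12)$. For $a\in\A_\delta$ set
\begin{equation}\label{Phi}
\Phi_\delta(a)=1+\frac{(1-a^2)(2ca+\sin 2ca)}{4a\cos^2(ca)\,(a\tan ca-\tan c)},
\end{equation}
with the limiting value $\Phi_\delta(0)=1-c\cot c$ when $\delta<1$.

\begin{theorem}\label{thmExplicit}
If $\delta\leq\frac12$ then $\rho(\delta)=1$. If $\frac12<\delta\leq1$ then
\[
\frac1{\rho(\delta)}=\min_{a\in\A_\delta}\Phi_\delta(a).
\]
In particular,
\begin{equation}\label{rho1}
\frac1{\rho(1)}=\min_{0<a<1/2}\Big\{\frac12+\frac1{2a^2}+\frac{\pi(1-a^2)}{a\sin2\pi a}\Big\}.
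\end{equation}
\end{theorem}

\begin{corollary}\label{corLow}
For $N=2,3,4$, the number $\delta_c(N)$ is the solution in $(\frac12,1)$ of $1-\pi\delta\cot\pi\delta=N$. That is,
\[
\delta_c(2)=0.6457\ldots,\qquad\delta_c(3)=0.7285\ldots,\qquad\delta_c(4)=0.7816\ldots.
\]
\end{corollary}

\begin{theorem}\label{thmAsymptotic}
As $\delta\to\infty$,
\[
\frac1{\rho(\delta)}=\frac{e^{2\pi\delta}}{8\pi\sqrt\delta}\big(1+O(\delta^{-1/2})\big).
\]
The same formula therefore holds for $N_c(\delta)$.
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}[$(1)$]
\item The minimum in \eqref{rho1} is about $14.198$ and is attained near $a=0.366$. We only need, and only prove, that it lies strictly between $14$ and $15$.
\smallskip

\item By scaling, Theorem \ref{thmReduction} covers every axis-parallel box. For side lengths $\ell_1,\dots,\ell_N$ the criterion reads $\sum_n\rho(\ell_n\delta_n/2)<1$.
\smallskip

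\item The Diophantine inequality for exponential sums in \cite{CEGK} was obtained there for $N\leq5$. Its only input is a minorant of positive mass with $\delta=1$, so it now holds for $N\leq14$.
\smallskip

\item We have no closed formula for $\rho(\delta)$ when $\delta>1$. Nor do we determine the largest possible mass of a minorant for $\delta=1$ and $2\leq N\leq14$, the quantity called $\nu(N)$ in \cite{CEGK}.
\end{enumerate}

\section{Preliminaries}
We use the normalization $\ft F(\boldsymbol\xi)=\int F(\bx)e^{-2\pi i\bx\cdot\boldsymbol\xi}d\bx$, and we always take the continuous representative of a function with compact spectrum. Two classical theorems will be needed; see \cite[Chapters 6 and 7]{B}.

\begin{theorem}[Paley-Wiener]
Let $f\in L^1(\R)$ or $f\in L^2(\R)$. The spectrum of $f$ lies in $[-\delta,\delta]$ if and only if $f$ extends to an entire function of exponential type at most $2\pi\delta$. In that case $|f(z)|\leq\|\ft f\|_1e^{2\pi\delta|\im z|}$.
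\end{theorem}

\begin{theorem}[Fej\'er-Riesz-Akhiezer]\label{FRA}
Every non-negative $g\in\B_\delta$ equals $|h|^2$ on $\R$ for some $h\in L^2(\R)$ with spectrum in $J=[-\delta/2,\delta/2]$.
\end{theorem}

We first record that the variables of a band-limited function can be handled one at a time. Let $\B(\delta_1,\dots,\delta_N)$ be the space of continuous, integrable, real valued functions with spectrum in $\prod_n[-\delta_n,\delta_n]$. Let $k_n$ be a real, even Schwartz function with $\ft{k}_n=1$ on $[-\delta_n,\delta_n]$.

\begin{lemma}\label{slice}
Let $F\in\B(\delta_1,\dots,\delta_N)$. If some of the variables are fixed, or if one variable is integrated against a bounded real function, the result belongs to the space $\B$ of the remaining variables.
\end{lemma}

\begin{proof}
Split the variables in any way as $\bx=(\bx',\bx'')$. The identity $F=F*(k_1\otimes\dots\otimes k_N)$ shows that $\bx'\mapsto F(\bx',\cdot)$ is a bounded continuous map into $L^1$. By Fourier inversion each $F(\bx',\cdot)$ has its spectrum in the corresponding box. This proves the first assertion, and the continuity in the second. Integrability and the location of the spectrum in the second follow from the first and Fubini's theorem.
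\end{proof}

Let $\CC_\delta$ be the cone of functions $f\in\B_\delta$ with $f\leq0$ on $E$. The next lemma is a version of the Markov-Luk\'acs theorem \cite[\S1.21]{Sz}.

\begin{lemma}\label{lukacs}
Every $f\in\CC_\delta$ can be written as $f=(1-x^2)\sigma-w$, where $\sigma$ and $w$ are non-negative and $\sigma,\,x^2\sigma,\,w\in\B_\delta$.
\end{lemma}

\begin{proof}
Assume $f\not\equiv0$. Let $a_1,\dots,a_m$ be the zeros of $f$ in $I$, repeated according to multiplicity, and put $P=\prod_j(x-a_j)$ and $v=-f/P$. The entire function $v$ is non-negative on $(1,\infty)$ and has no zero in $I$, so it is positive on $I$. On $(-\infty,-1)$ we have $(-1)^mv\geq0$. Since $v(-1)>0$, the number $m$ is even and $v\geq0$ on $\R$.

Expanding the product by means of
\[
x-a_j=\tfrac{1+a_j}2(x-1)+\tfrac{1-a_j}2(x+1),
\]
we see that $P$ is a combination of the polynomials $(x-1)^k(x+1)^{m-k}$ with non-negative coefficients. Separating even and odd $k$ gives $P=P_0+(x^2-1)P_1$, where $P_0,P_1\geq0$ on $\R$ and both $P_0$ and $x^2P_1$ have degree at most $m$. Take $w=P_0v$ and $\sigma=P_1v$. The functions $w$, $\sigma$ and $x^2\sigma$ have exponential type at most $2\pi\delta$ and are $O(|f(x)|)$ for large real $x$, so they belong to $\B_\delta$.
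\end{proof}

Let $\HH$ be the space of complex valued $h$ with spectrum in $J$ such that $h,\,xh\in L^2(\R)$. Equivalently, $\ft h$ lies in the Sobolev space $H_0^1(J)$. We call an admissible pair \emph{reduced} if
\begin{equation}\label{reduced}
g=|h_0|^2\quad\text{and}\quad g-u=(1-x^2)|h_1|^2,
\end{equation}
where $h_0\in L^2(\R)$ has spectrum in $J$ and $h_1\in\HH$.

\begin{lemma}\label{reducedLemma}
The infimum in \eqref{rho} may be restricted to reduced pairs.
\end{lemma}

\begin{proof}
Given an admissible pair, write $g-u=(1-x^2)\sigma-w$ as in Lemma \ref{lukacs}. The pair $(g+w,u)$ is admissible and its ratio is no larger. Now apply Theorem \ref{FRA} to $g+w$ and to $\sigma$.
\end{proof}

\section{Reduction to One Dimension}
The obstruction to minorants in $\R^N$ is built from a solution of the problem dual to \eqref{rho}.

\begin{proposition}\label{dual}
For every $\delta>0$ there is a finite non-negative measure $\mu$ on $I$ such that all $f\in\CC_\delta$ satisfy both
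\begin{equation}\label{dualIneq}
\int f\leq(1-\rho(\delta))\int_If\,d\mu\qquad\text{and}\qquad\int f\leq\int_If\,d\mu.
\end{equation}
\end{proposition}

\begin{proof}
Put $\kappa=1-\rho(\delta)$. For a real function $\phi\in C(I)$ let
\[
p(\phi)=\inf\Big\{\int g:\ g\in\B_\delta,\ g\geq0\text{ on }\R,\ g\geq\phi\text{ on }I\Big\}.
\]
Some non-negative element of $\B_\delta$ is positive on $I$, so $p$ is a finite sublinear functional. Let $f\in\CC_\delta$ and let $g$ compete in the definition of $p(f)$. Then $g\geq f$ on $\R$, and either $g\equiv0$ or $(g,g-f)$ is admissible. In both cases $\int f\leq\kappa\int g$. Hence
\begin{equation}\label{fp}
\int f\leq\kappa\,p(f)\qquad(f\in\CC_\delta).
\end{equation}
If $\kappa=0$ we can therefore take $\mu=0$. Otherwise define
\[
q(\phi)=\inf_{f\in\CC_\delta}\Big(p(\phi+f)-\kappa^{-1}\int f\Big).
\]
By \eqref{fp} we have $-p(-\phi)\leq q(\phi)\leq p(\phi)$, and $q$ is sublinear because $\CC_\delta$ is a convex cone. The Hahn-Banach theorem gives a linear functional $\mu\leq q$ on $C(I)$. If $\phi\leq0$ then $\mu(\phi)\leq p(\phi)=0$, so $\mu$ is a finite non-negative measure.

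For $f\in\CC_\delta$ we have $-\mu(f)\leq q(-f)\leq-\kappa^{-1}\int f$, which is the first inequality in \eqref{dualIneq}. For the second, write $f=f_1-w$ with $f_1=(1-x^2)\sigma$, as in Lemma \ref{lukacs}. Then $f_1\in\CC_\delta$, $\mu(f_1)\geq0$ and $\mu(w)\leq p(w)\leq\int w$. Thus
\[
\int f=\int f_1-\int w\leq\kappa\mu(f_1)-\mu(w)\leq\mu(f).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thmReduction}}
Write $\rho_n=\rho(\delta_n)$.
\smallskip

{\it Step 1: sufficiency.} This is Selberg's construction, applied to other one dimensional functions; the functions of \cite{KMPO} have the same form. If $\sum_n\rho_n<1$, choose admissible pairs $(g_n,u_n)$ in $\B_{\delta_n}$ with $\int g_n=1$ and $\sum_n\int u_n<1$. Set
\begin{equation}\label{selberg}
F(\bx)=\prod_{j=1}^Ng_j(x_j)-\sum_{n=1}^Nu_n(x_n)\prod_{j\neq n}g_j(x_j).
\end{equation}
This function is bounded, has the required spectrum, and has integral $1-\sum_n\int u_n>0$. If $x_n\in E$ for some $n$, then
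\[
F(\bx)\leq\big(g_n(x_n)-u_n(x_n)\big)\prod_{j\neq n}g_j(x_j)\leq0.
\]
So $F/\sup F$ is a minorant of $\mathbf 1_{Q_N}$ with positive integral.
\smallskip

{\it Step 2: necessity.} Assume that $\sum_n\rho_n\geq1$, and let $F\in\B(\delta_1,\dots,\delta_N)$ satisfy $F\leq\mathbf 1_{Q_N}$. By continuity, $F(\bx)\leq0$ as soon as one coordinate of $\bx$ lies in $E$. Let $\mu_n$ be the measure of Proposition \ref{dual} for $\delta_n$, and consider the bounded functions
\[
A_n=\mu_n*k_n,\qquad B_n=1-A_n.
\]
For $f\in\B_{\delta_n}$ we have $\int fA_n=\int_If\,d\mu_n$, so \eqref{dualIneq} becomes
\begin{equation}\label{AB}
\int f\,(B_n+\rho_nA_n)\leq0\quad\text{and}\quad\int fB_n\leq0\qquad(f\in\CC_{\delta_n}).
\end{equation}
Moreover, if $f\leq0$ on all of $\R$, then both $\int fA_n\leq0$ and $\int fB_n\leq0$.

For $X\subset\{1,\dots,N\}$ put
\[
m_X=\int_{\R^N}F(\bx)\prod_{j\in X}B_j(x_j)\prod_{j\notin X}A_j(x_j)\,d\bx.
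\]
Since $A_j+B_j=1$, we have $\int F=\sum_Xm_X$. Fix $n$, and integrate each variable $x_j$ with $j\neq n$ against either $A_j$ or $B_j$. By Lemma \ref{slice} the result is a function $f(x_n)$ in $\B_{\delta_n}$. For fixed $x_n\in E$ the function $F$ is non-positive for all values of the other variables, and each of the successive integrations preserves this. Hence $f\in\CC_{\delta_n}$, and \eqref{AB} gives
\[
m_{\{n\}}\leq-\rho_nm_\emptyset,\qquad m_X\leq0\quad\text{whenever }n\in X.
\]
If $m_\emptyset\leq0$, then every $m_X$ is non-positive and $\int F\leq0$. If $m_\emptyset>0$, then
\[
\int F\leq m_\emptyset+\sum_{n=1}^Nm_{\{n\}}\leq\Big(1-\sum_{n=1}^N\rho_n\Big)m_\emptyset\leq0.
\]
So no minorant has positive integral.\qed

\section{Explicit Minorants for $\delta\leq1$}
On $\HH$ consider the Hermitian form
\[
[h,k]=\int(1-x^2)h\overline k\,dx=\int_J\Big(\ft h\,\overline{\ft k}-\frac1{4\pi^2}(\ft h)'\,\overline{(\ft k)'}\Big)d\xi.
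\]
The Dirichlet eigenfunctions of $J$ diagonalize it, with eigenvalues $1-j^2/(4\delta^2)$, $j\geq1$. If $\delta\leq\frac12$ the form is non-positive. Then $\int(g-u)\leq0$ for every reduced pair, and so $\rho(\delta)=1$.

For the rest of this section $\frac12<\delta\leq1$, so that exactly one eigenvalue is positive. Recall that $c=\pi\delta$, and introduce the meromorphic function
\begin{equation}\label{tau}
\tau(y)=\sqrt y\,\tan(c\sqrt y)=\frac2c\sum_{k\geq0}\frac y{\lambda_k-y},\qquad\lambda_k=\frac{(k+1/2)^2}{\delta^2}.
\end{equation}
For $a\in\A_\delta\cup\{1\}$ define
\[
G_a(x)=\int_J\cos(2\pi a\xi)e^{2\pi ix\xi}d\xi=\frac{\cos cx\,\cos ca}\pi\cdot\frac{\tau(x^2)-\tau(a^2)}{x^2-a^2},
\]
and for $a\in\A_\delta$ define
\[
S_a=G_a-\frac{\cos ca}{\cos c}\,G_1.
\]
We abbreviate $y=x^2$, $b=a^2$ and $D=\tau(b)-\tau(1)$. For $a\in\A_\delta$ we have $D>0$ and
\begin{equation}\label{Gnorm}
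\int G_a^2=G_a(a)=\int_J\cos^2(2\pi a\xi)\,d\xi=\frac\delta2\Big(1+\frac{\sin2ca}{2ca}\Big)\geq\frac\delta2.
\end{equation}
The definitions give
\begin{equation}\label{ratio}
\frac{S_a(x)}{G_a(x)}=1+\frac{(y-b)(\tau(y)-\tau(1))}{(1-y)(\tau(y)-\tau(b))}.
\end{equation}
Formula \eqref{Phi} says that $\Phi_\delta(a)=1+(1-b)\tau'(b)/D$. Letting $x\to a$ in \eqref{ratio} we find that $S_a(a)>0$ and
\begin{equation}\label{ratioAta}
\frac{G_a(a)}{S_a(a)}=1-\frac1{\Phi_\delta(a)}.
\end{equation}

On $J$ the Fourier transform of $S_a$ is $\phi(\xi)=\cos2\pi a\xi-\frac{\cos ca}{\cos c}\cos2\pi\xi$. It vanishes at the endpoints of $J$, so $S_a\in\HH$. Also $\phi+\phi''/(4\pi^2)=(1-a^2)\cos2\pi a\xi$. Integration by parts then gives, for $h\in\HH$,
\begin{equation}\label{reproduce}
[h,S_a]=(1-a^2)\frac{h(a)+h(-a)}2,\qquad[S_a,S_a]=(1-a^2)S_a(a)>0.
\end{equation}

\begin{lemma}\label{twoPoint}
For every $a\in\A_\delta$ we have $1/\rho(\delta)\leq\Phi_\delta(a)$.
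\end{lemma}

\begin{proof}
Let $(g,u)$ be a reduced pair as in \eqref{reduced}, and let $f=g-u$. The form has only one positive eigenvalue and $[S_a,S_a]>0$, so it is non-positive on the subspace where $[h,S_a]=0$. Therefore, by \eqref{reproduce} and because $f\leq g$,
\[
\int f=[h_1,h_1]\leq\frac{|[h_1,S_a]|^2}{[S_a,S_a]}\leq\frac{f(a)+f(-a)}{2S_a(a)}\leq\frac{g(a)+g(-a)}{2S_a(a)}.
\]
Let $h_e$ and $h_o$ be the even and odd parts of $h_0$. The Cauchy-Schwarz inequality on $J$ and \eqref{Gnorm} give
\begin{align*}
\frac{g(a)+g(-a)}2&=|h_e(a)|^2+|h_o(a)|^2\\
&\leq G_a(a)\|h_e\|_2^2+(\delta-G_a(a))\|h_o\|_2^2\leq G_a(a)\int g.
\end{align*}
By \eqref{ratioAta} we get $\int f\leq(1-1/\Phi_\delta(a))\int g$, that is, $\int g\leq\Phi_\delta(a)\int u$.
\end{proof}

The next lemma supplies a value of $a$ for which this bound is attained.

\begin{lemma}\label{touch}
There is an $a\in\A_\delta$ such that the function $\sqrt{1-x^2}\,S_a(x)/G_a(x)$ is finite and non-negative on $I$ and attains its maximum over $I$ at $x=a$. If $\delta<1$ and $1-c\cot c\leq2c^2/3$, one can take $a=0$.
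\end{lemma}

\begin{proof}
{\it Step 1: partial fractions.} Let $a\in\A_\delta$ and $\tau_0=\tau(b)\geq0$. By \eqref{tau}, the function $\tau$ is real only on the real axis and has positive derivative between its poles. It vanishes at the points $k^2/\delta^2$. Hence the solutions of $\tau(y)=\tau_0$ are simple and form a sequence $b=b_0<b_1<\cdots$ with
\[
k^2/\delta^2\leq b_k<\lambda_k.
\]
We have $b_1>1$, since either $\delta<1$ or $\tau_0>0$. Differentiating $\tau$ gives
\[
r_k:=\frac1{\tau'(b_k)}=\frac2c\cdot\frac{b_k}{b_k+\gamma}\quad(k\geq1),\qquad\text{where }\gamma=\tau_0^2+\frac{\tau_0}c.
\]
On the circles $|y|=\lambda_k$ the function $\cot(c\sqrt y)$ is uniformly bounded, so $1/(\tau(y)-\tau_0)=O(|y|^{-1/2})$ on them as $k\to\infty$. With $r_0=1/\tau'(b)$, the residue theorem yields
\[
R(y):=\frac{y-b}{\tau(y)-\tau_0}=r_0+\sum_{k\geq1}r_k\frac{y-b}{y-b_k}.
\]
Since $DR(1)=-(1-b)$, formula \eqref{ratio} can be rewritten as
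\[
\frac{S_a(x)}{G_a(x)}=D\,\frac{R(y)-R(1)}{1-y}=D\sum_{k\geq1}\frac{r_k(b_k-b)}{(b_k-1)(b_k-y)}.
\]
In terms of $t=\sqrt{1-x^2}\in[0,1]$, the function in the lemma is therefore
\[
\psi(t)=D\sum_{k\geq1}\frac{r_k(b_k-b)}{b_k-1}\cdot\frac t{b_k-1+t^2},
\]
which is finite and non-negative. The function $t/(\beta+t^2)$ is concave for $0\leq t\leq\sqrt{3\beta}$. Thus $\psi$ is concave on $[0,1]$ if $b_1\geq\frac43$. At the point corresponding to $x=a$ we have $\psi'(\sqrt{1-b})=\frac{2D}c\Sigma(a)$, where
\[
\Sigma(a)=\sum_{k\geq1}\frac{b_k}{b_k+\gamma}\cdot\frac{b_k+b-2}{(b_k-1)(b_k-b)}.
\]
This series converges locally uniformly in $a$, so $\Sigma$ is continuous on $\A_\delta$.
\smallskip

{\it Step 2: if $b_1\leq\frac43$, then $\Sigma(a)<0$.} From $1/\delta^2\leq b_1\leq\frac43$ we get $c\geq\sqrt3\pi/2>\frac83$ and $\pi\leq c\sqrt{b_1}\leq2\pi/\sqrt3<7\pi/6$. Using also $\tau_0=a\tan ca\geq cb$, we obtain
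\[
\tau_0=\tau(b_1)<\frac2{\sqrt3}\tan\frac\pi6=\frac23,\qquad b\leq\frac{\tau_0}c<\frac14,\qquad\gamma<\frac49+\frac14<\frac7{10}.
\]
The term $k=1$ of $\Sigma(a)$ is then
\[
-\frac{b_1}{b_1+\gamma}\cdot\frac1{b_1-1}\cdot\Big(1-\frac{2(b_1-1)}{b_1-b}\Big)\leq-\frac{10}{17}\cdot3\cdot\frac5{13}<-\frac23.
\]
Since $b<\frac12$ we have $b_k(b_k+b-2)\leq(b_k-1)(b_k-b)$. So each term with $k\geq2$ is at most $1/b_k\leq1/k^2$, and these terms add up to at most $\pi^2/6-1<\frac23$.
\smallskip

{\it Step 3: the choice of $a$.} By Steps 1 and 2, $\psi$ is concave on $[0,1]$ whenever $\Sigma(a)\geq0$. Hence $a$ has the required property if $\Sigma(a)=0$. It also has it if $a=0$ and $\Sigma(0)\geq0$, because $x=0$ corresponds to the endpoint $t=1$.

As $a\to\frac1{2\delta}$ we have $b_1\to\lambda_1\geq\frac94$, so that all terms of $\Sigma(a)$ are eventually positive. Thus either $\Sigma$ has a zero in $\A_\delta$, and we are done, or $\Sigma>0$ on $\A_\delta$. If $\delta=1$, Step 2 excludes the second case, since $b_1\to1$ as $a\to0$. If $\delta<1$, we take $a=0$ in the second case.

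Finally, for $\delta<1$ and $a=0$ we have $\gamma=0$ and $b_k=\pi^2k^2/c^2$, whence
\[
\Sigma(0)=\sum_{k\geq1}\Big(\frac2{b_k}-\frac1{b_k-1}\Big)=\frac{c^2}3-\frac{1-c\cot c}2.
\]
This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thmExplicit}}
Take $a$ as in Lemma \ref{touch} and define
\begin{equation}\label{extremalPair}
g(x)=(1-a^2)\frac{S_a(a)^2}{G_a(a)^2}\,G_a(x)^2,\qquad u(x)=g(x)-(1-x^2)S_a(x)^2.
\end{equation}
Both functions lie in $\B_\delta$. Clearly $u\geq g\geq0$ on $E$, and Lemma \ref{touch} says that $u\geq0$ on $I$. So the pair is admissible. By \eqref{Gnorm}, \eqref{reproduce} and \eqref{ratioAta},
\[
\frac{\int u}{\int g}=1-\frac{(1-a^2)S_a(a)}{(1-a^2)S_a(a)^2/G_a(a)}=\frac1{\Phi_\delta(a)}.
\]
Together with Lemma \ref{twoPoint}, this shows that $1/\rho(\delta)=\Phi_\delta(a)=\min\Phi_\delta$.\qed

\subsection{Proof of Theorem \ref{thm14}}
By Theorems \ref{thmReduction} and \ref{thmExplicit}, it suffices to show that $14<\min\Phi_1<15$. Write
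\[
\Phi_1(a)=\frac12+\frac1{2a^2}+T(a),\qquad T(a)=\frac{\pi(1-a^2)}{a\sin2\pi a}.
\]
On $(0,\frac12)$ we have
\[
(\log T)''=\frac{4\pi^2}{\sin^22\pi a}+\frac1{a^2}-\frac{2(1+a^2)}{(1-a^2)^2}\geq4\pi^2-\frac{40}9>0,
\]
so $\Phi_1$ is convex. Direct evaluation gives
\begin{align*}
\Phi_1(\tfrac13)&=5+\tfrac{16\pi}{3\sqrt3}=14.673\ldots,\\
\Phi_1'(\tfrac13)&=-27-\tfrac{16\pi}{3\sqrt3}\big(\tfrac{15}4-\tfrac{2\pi}{\sqrt3}\big)=-28.18\ldots,\\
\Phi_1(\tfrac38)&=\tfrac{73}{18}+\tfrac{55\sqrt2\,\pi}{24}=14.237\ldots,\\
\Phi_1'(\tfrac38)&=-\tfrac{512}{27}+\tfrac{55\sqrt2\,\pi}{24}\big(2\pi-\tfrac{48}{55}-\tfrac83\big)=8.97\ldots.
\end{align*}
In particular $\min\Phi_1<15$. For $a\leq\frac7{20}$ the tangent line at $\frac13$ gives $\Phi_1(a)>14.67-\frac{29}{60}>14$. For $a\geq\frac7{20}$ the tangent line at $\frac38$ gives $\Phi_1(a)>14.23-\frac9{40}>14$.\qed
\smallskip

\noindent{\bf Remark.} For $N\leq14$, a minorant of positive mass is obtained by using the pair \eqref{extremalPair} in every coordinate of \eqref{selberg} and dividing by the supremum.

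\subsection{Proof of Corollary \ref{corLow}}
The function $1-c\cot c$ increases strictly from $1$ to $\infty$ on $(\pi/2,\pi)$. It takes the values $N=2,3,4$ at $c=2.028\ldots$, $2.288\ldots$ and $2.455\ldots$, and in each case $2c^2/3>N$. By Lemma \ref{touch} and the proof of Theorem \ref{thmExplicit}, $1/\rho(\delta)=1-c\cot c$ in a neighborhood of each of these points. Since $\rho$ is non-increasing, $N<1/\rho(\delta)$ holds exactly when $\pi\delta$ exceeds the corresponding point.\qed

\section{Asymptotics for Large $\delta$}
Now $\delta>0$ is arbitrary and still $c=\pi\delta$. Let $\Omega=\C\setminus E$, and let $s(z)=\sqrt{1-z^2}$ be the branch on $\Omega$ with $s(0)=1$. Its boundary values on $E$ are purely imaginary. Writing $z=\sin\zeta$ with $|\re\zeta|<\pi/2$, so that $s=\cos\zeta$, one sees that
\begin{equation}\label{sBounds}
|\im z|\leq\re s(z)\leq|s(z)|\leq1+|z|.
\end{equation}
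For $-1<x<1$, a conformal map of the unit disc onto $\Omega$ sending $0$ to $x$ is
\[
\varphi_x(w)=\frac{xw^2+2w+x}{w^2+2xw+1},\qquad\text{with}\quad\varphi_x'(w)=\frac{2(1-x^2)(1-w^2)}{(w^2+2xw+1)^2}.
\]
It maps both the upper and the lower half of the unit circle onto $E\cup\{\infty\}$. So the harmonic measure of $\Omega$ at $x$, with the two sides of $E$ added together, has the probability density
\[
\omega_x(t)=\frac1{\pi|\varphi_x'(e^{i\theta})|}=\frac{\sqrt{1-x^2}}{\pi|t-x|\sqrt{t^2-1}},\qquad t=\varphi_x(e^{i\theta})\in E.
\]
All zeros and poles of $\varphi_x'$ in $\C$ lie on the unit circle, so the mean of $\log|\varphi_x'|$ over the circle is $\log|\varphi_x'(0)|$. Thus
\begin{equation}\label{entropy}
\int_E\omega_x\log\omega_x=-\log\big(2\pi(1-x^2)\big).
\end{equation}
We will also use the following instance of Laplace's method, as $\delta\to\infty$:
\begin{equation}\label{laplace}
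\int_{-1/2}^{1/2}e^{2cs(x)}\big(1+O(x^2)\big)dx=\frac{e^{2\pi\delta}}{\sqrt\delta}\big(1+O(\delta^{-1})\big).
\end{equation}
Both the upper and the lower bound for $1/\rho(\delta)$ come from the function
\[
M_u(x)=\frac14\exp\Big(2cs(x)+\int_E\omega_x\log u\Big),\qquad-1<x<1.
\]

\begin{lemma}\label{upperLemma}
Every reduced pair satisfies $g-u\leq M_u$ on $(-1,1)$. Consequently, for all $\delta>0$,
\begin{equation}\label{upper}
\frac1{\rho(\delta)}\leq1+\frac14\int_{-1}^1e^{2cs(x)}\min\Big\{\frac1{2\pi(1-x^2)},\,2\delta\Big\}dx.
\end{equation}
\end{lemma}

\begin{proof}
Let $f=g-u$ and fix $x\in(-1,1)$. Multiply $h_0$ and $h_1$ in \eqref{reduced} by unimodular constants so that $h_0(x),h_1(x)\geq0$. Put $H_j(z)=\frac12\big(h_j(z)+\overline{h_j(\bar z)}\big)$ and
\[
H(z)=\big(H_0(z)+s(z)H_1(z)\big)e^{-cs(z)}.
\]
The functions $H_0$, $H_1$ and $zH_1$ are $O(e^{c|\im z|})$, so $H$ is bounded and analytic in $\Omega$ by \eqref{sBounds}. On either side of $E$,
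\[
|H(t)|^2=H_0(t)^2+(t^2-1)H_1(t)^2\leq g(t)-f(t)=u(t).
\]
Jensen's inequality for the bounded analytic function $H\circ\varphi_x$ gives $|H(x)|^2\leq\exp\int_E\omega_x\log u$. Since $0\leq f(x)\leq g(x)$,
\[
4f(x)\leq\big(\sqrt{g(x)}+\sqrt{f(x)}\big)^2=e^{2cs(x)}H(x)^2\leq4M_u(x).
\]
This is the first assertion. Next, by \eqref{entropy} and the concavity of the logarithm,
\[
\exp\int_E\omega_x\log u=\frac1{2\pi(1-x^2)}\exp\int_E\omega_x\log\frac u{\omega_x}\leq\frac{\int u}{2\pi(1-x^2)}.
\]
The left side is also at most $\sup u\leq\|\ft u\|_1\leq2\delta\int u$. As $\int g\leq\int u+\int_If$, we obtain \eqref{upper} from Lemma \ref{reducedLemma}.
\end{proof}

For the opposite direction we use a construction modeled on the Bernstein-Szeg\H o polynomials \cite[\S2.6]{Sz}.

\begin{lemma}\label{lowerLemma}
Let $u\in\B_\delta$ be non-negative, and assume that $u(t)\geq\ep/t^2$ on $E$ for some $\ep>0$. Then there is a $g$ such that $(g,u)$ is admissible and $g\geq M_u$ on $(-1,1)$.
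\end{lemma}

\begin{proof}
Identify $\Omega$ with the unit disc through $z=\varphi_0(w)=2w/(1+w^2)$, and note that $1+s(z)=2/(1+w^2)$. On the unit circle,
\[
\tfrac\ep4|1+w^2|^2\leq u(\varphi_0(w))\leq\sup u,
\]
and $\log u(\varphi_0(w))$ is smooth except at $w=\pm i$. Let $V$ be the outer function with boundary modulus $\sqrt{u\circ\varphi_0}$ that is positive at the origin. It extends continuously and without zeros to the closed disc minus $\{\pm i\}$. Regard $V$ as a function of $z\in\Omega$. By symmetry $V(\bar z)=\overline{V(z)}$, and since $1+w^2$ is outer,
\begin{equation}\label{Vbounds}
\frac{\ep}{|1+s(z)|^2}\leq|V(z)|^2\leq\sup u.
\end{equation}
Define on $\Omega$
\[
W=e^{cs}V,\qquad G=\frac12\Big(W+\frac uW\Big).
\]
At each $t\in E$ the boundary values $W_\pm(t)$ from above and below are complex conjugates, and $|W_\pm(t)|^2=u(t)$. Hence both boundary values of $G$ equal $\re W_+(t)$. So $G$ extends continuously to $\C$, and it is entire by Morera's theorem.

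By \eqref{sBounds}, \eqref{Vbounds} and the estimate $u(z)=O(e^{2c|\im z|})$, we have $G(z)=O\big((1+|z|)e^{c|z|}\big)$. Thus $g=G^2$ has exponential type at most $2\pi\delta$. It is non-negative on $\R$, and $g\leq u$ on $E$, so it is integrable. On $(-1,1)$ we have $W>0$ and $\log V(x)^2=\int_E\omega_x\log u$. Therefore $g\geq W^2/4=M_u>0$ there.
\end{proof}

\subsection{Proof of Theorem \ref{thmAsymptotic}}
In \eqref{upper} the range $|x|>\frac12$ contributes $O(\delta e^{\sqrt3c})$. So \eqref{laplace} gives
\[
\frac1{\rho(\delta)}\leq\frac{e^{2\pi\delta}}{8\pi\sqrt\delta}\big(1+O(\delta^{-1})\big).
\]

For the lower bound, extend $\omega_0$ by zero to $\R$ and convolve it with the Fej\'er kernel:
\[
u=\omega_0*K,\qquad K(t)=\delta\Big(\frac{\sin\pi\delta t}{\pi\delta t}\Big)^2.
\]
Then $u\in\B_\delta$ is even and strictly positive, and $\int u=1$. The function $\omega_0$ is convex on $(1,\infty)$ and $K$ is even, so for $t>1$
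\[
u(t)\geq\int_{|v|<t-1}\omega_0(t-v)K(v)\,dv\geq\omega_0(t)\,\eta\big(\delta(t-1)\big),
\]
where $\eta(r)=\int_{-r}^r\big(\frac{\sin\pi v}{\pi v}\big)^2dv$. In particular Lemma \ref{lowerLemma} applies to $u$.

We have $\eta(r)\sim2r$ as $r\to0$ and $1-\eta(r)=O(1/r)$ as $r\to\infty$, so $1/\eta(r)\leq1+C/r$ with an absolute constant $C$. Since $\omega_0(t)\leq(|t|-1)^{-1/2}$,
\[
\int_E\omega_0(t)\log\frac1{\eta(\delta(|t|-1))}\,dt\leq\frac2{\sqrt\delta}\int_0^\infty\log\Big(1+\frac Cr\Big)\frac{dr}{\sqrt r}=O(\delta^{-1/2}).
\]
Moreover, uniformly for $|x|\leq\frac12$ and $|t|>1$,
\[
\frac{\omega_x(t)+\omega_x(-t)}{2\omega_0(t)}=\frac{t^2\sqrt{1-x^2}}{t^2-x^2}=1+O(x^2).
\]
As $u$ is even and $\omega_0\log\omega_0$ is integrable on $E$, these estimates and \eqref{entropy} give
\[
\int_E\omega_x\log u\geq-\log(2\pi)-O(x^2+\delta^{-1/2})\qquad(|x|\leq\tfrac12).
\]
With $g$ from Lemma \ref{lowerLemma}, and by \eqref{laplace}, we conclude that
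\[
\frac1{\rho(\delta)}\geq\int g\geq\int_{-1/2}^{1/2}M_u(x)\,dx\geq\frac{e^{2\pi\delta}}{8\pi\sqrt\delta}\big(1-O(\delta^{-1/2})\big).
\]
This matches the upper bound.\qed

\subsection{Proof of Theorem \ref{thmThreshold}}
By Theorem \ref{thmReduction}, the answer to Question \ref{mainQuestion} is positive exactly on the set $\{\delta:N\rho(\delta)<1\}$. This set is a half-line, because $\rho$ is non-increasing and tends to $0$. Let $\delta_c(N)$ be its endpoint.

The half-line is open. Indeed, let $(g,u)$ be an admissible pair in $\B_\delta$ with $N\int u<\int g$. Add to $u$ a non-negative element of $\B_\delta$ that is positive on $I$ and small enough to preserve this inequality. Then $g(x)\leq u(x)$ for $|x|\geq\theta$, with some $0<\theta<1$. The pair $(g(\theta x),u(\theta x))$ is admissible in $\B_{\theta\delta}$, and so $N\rho(\theta\delta)<1$.

Since $\rho>0$, we have $\delta_c=\delta_c(N)\to\infty$ as $N\to\infty$. Letting $\delta$ tend to $\delta_c$ from both sides in Theorem \ref{thmAsymptotic} gives
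\[
\log N=2\pi\delta_c-\tfrac12\log\delta_c-\log(8\pi)+O(\delta_c^{-1/2}).
\]
Hence $2\pi\delta_c=\log N+O(\log\log N)$, and
\[
\log\delta_c=\log\log N-\log(2\pi)+O\Big(\frac{\log\log N}{\log N}\Big).
\]
Substituting this back, and using $\log(8\pi)-\frac12\log(2\pi)=\frac12\log(32\pi)$, we obtain the stated expansion.\qed

\begin{thebibliography}{9}

\bibitem{B} R. P. Boas, \emph{Entire Functions}, Academic Press, New York, 1954.

\bibitem{CEGK} J. Carruth, N. Elkies, F. Gon\c calves and M. Kelly, \emph{The Beurling-Selberg box minorant problem via linear programming bounds}, arXiv:1702.04579.

\bibitem{G} F. Gon\c calves, \emph{A note on band-limited minorants of an Euclidean ball}, Proc. Amer. Math. Soc. {\bf 146} (2018), 2063--2068.

\bibitem{HV} J. J. Holt and J. D. Vaaler, \emph{The Beurling-Selberg extremal functions for a ball in Euclidean space}, Duke Math. J. {\bf 83} (1996), 203--248.

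\bibitem{KMPO} S. Kunis, H. M. M\"oller, T. Peter and U. von der Ohe, \emph{Prony's method under an almost sharp multivariate Ingham inequality}, J. Fourier Anal. Appl. {\bf 24} (2018), 1306--1318; arXiv:1705.11017.

\bibitem{OU} A. Olevskii and A. Ulanovskii, \emph{On multi-dimensional sampling and interpolation}, Anal. Math. Phys. {\bf 2} (2012), 149--170.

\bibitem{S} A. Selberg, \emph{Lectures on sieves}, in Collected Papers, Vol. II, Springer, Berlin, 1991.

\bibitem{Sz} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., Providence, RI, 1975.

\bibitem{V} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. {\bf 12} (1985), 183--216.

\end{thebibliography}

\end{document}
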